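\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem*{theorem}{Theorem}
\newtheorem*{lemma}{Lemma}
\newtheorem*{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{example}{Example}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sE}{\mathsf{E}}
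\newcommand{\sP}{\mathsf{P}}
\newcommand{\sT}{\mathrm{T}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\ep}{\epsilon}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\Pairs}{\mathsf{Pairs}}
\newcommand{\Th}{\mathrm{Th}}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tot}{tot}

\title{Refined stable pairs and Jacobi forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the K-theoretic stable pair partition function of the local half K3 surface is, in every base degree, a meromorphic $E_8$ Jacobi form in both $\Omega$-background parameters. Its weight, index and denominator are the ones conjectured by Gu, Huang, Kashani-Poor and Klemm for the E-string. The main tool is a bilinear relation for refined partition functions of local surfaces, which we obtain from the rigidity of rank-$2$ framed sheaves.
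\end{abstract}

\section{Introduction}

\subsection{Refined curve counting}

\subsubsection{}

Let $S$ be a smooth projective rational surface over $\bC$ with canonical class $K$, and let $X \coloneqq \tot(K)$. The torus $\bC^\times_\kappa$ scaling the fibers of $X \to S$ acts with proper fixed loci on the moduli spaces $\Pairs_{n,\beta}(X)$ of stable pairs \cite{PT}. Following Nekrasov and Okounkov \cite{NO}, the {\it refined partition function} of $X$ is
\[ \sZ(q, Q) \coloneqq \sum_{n, \beta} (-q)^n Q^\beta \, \chi\left(\Pairs_{n,\beta}(X), \hat\cO^{\vir}\right), \qquad \hat\cO^{\vir} \coloneqq \cO^{\vir} \otimes K_{\vir}^{1/2}. \]
Its coefficients are defined by localization and lie in $\bQ(\kappa^{1/2})$. This is the mathematical definition of the refined topological string on $X$.

\subsubsection{}

If $S$ is a toric del Pezzo surface, then $\sZ$ is computed by the refined topological vertex \cite{IKV, NO}. Much less is known for other surfaces. Every rational surface deforms to a toric one, but the moduli spaces of the toric surface are usually not proper, and then the refined vertex no longer computes $\sZ$.

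\subsection{The half K3 surface}

\subsubsection{} \label{sec:variables}

Let $S$ be the blow-up of $\bP^2$ at nine points. It is deformation equivalent to a rational elliptic surface, or {\it half K3}, with fiber class $F \coloneqq -K$. Let $\sigma$ be the last exceptional curve. The orthogonal complement of $\sigma$ and $F$, with the form $(\lambda, \mu) \coloneqq -\lambda \cdot \mu$, is the lattice $E_8$. Write $\ee(x) \coloneqq e^{2\pi i x}$ and $p \coloneqq \ee(\tau)$, and set
\[ Q^{k\sigma + nF + \lambda} = \Phi^k p^{n - k/2} \ee((\lambda, m)), \qquad q = \ee\left(\tfrac{\ep_1 - \ep_2}{2}\right), \qquad \kappa^{1/2} = \ee\left(\tfrac{\ep_1 + \ep_2}{2}\right), \]
where $m \in E_8 \otimes \bC$. Let $\sZ_{\mathrm{fib}}$ be the part of $\sZ$ of {\it base degree} $k = 0$, and expand
\[ \frac{\sZ}{\sZ_{\mathrm{fib}}} = \sum_{k \ge 0} \Phi^k \, \sZ_k(\tau, m, \ep_1, \ep_2). \]
In physics, $\sZ_k$ is the elliptic genus of $k$ {\it E-strings}.

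\subsubsection{}

Let $I(-,-)$ be an integral symmetric form on a lattice $\Gamma$, and write $I(u) \coloneqq I(u,u)$. A meromorphic function $\phi$ on $\bH \times (\Gamma \otimes \bC)$ is a {\it Jacobi form} of weight $\omega$ and index $I$ if
\begin{align*}
\phi(\tau, u + \lambda\tau + \mu) &= (-1)^{I(\lambda + \mu)} \ee\left(-\tfrac12 I(\lambda)\tau - I(\lambda, u)\right) \phi(\tau, u), \\
\phi\left(\tfrac{a\tau + b}{c\tau + d}, \tfrac{u}{c\tau + d}\right) &= (c\tau + d)^\omega \, \ee\left(\tfrac{c I(u)}{2(c\tau + d)}\right) \phi(\tau, u)
\end{align*}
for all $\lambda, \mu \in \Gamma$ and all $\begin{psmallmatrix} a & b \\ c & d \end{psmallmatrix} \in \SL(2, \bZ)$. It is {\it weak} if it is holomorphic and its Fourier expansion has no negative powers of $p$. For example,
\[ \vartheta(x) \coloneqq \left(\ee(\tfrac x2) - \ee(-\tfrac x2)\right) \prod_{n \ge 1} \frac{(1 - p^n \ee(x))(1 - p^n \ee(-x))}{(1 - p^n)^2}, \qquad \Theta(m) \coloneqq \sum_{\lambda \in E_8} p^{(\lambda,\lambda)/2} \ee((\lambda, m)) \]
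are weak Jacobi forms of weights $-1$ and $4$ and indices $x^2$ and $(m,m)$. We write $\vartheta(\tau; x)$ when the modular parameter needs to be displayed. Let $\eta$ be the Dedekind eta function.

\subsubsection{}

The modularity of curve counts on the half K3 was first observed in \cite{MNW, HST}. In the unrefined case $\kappa = 1$, Huang, Katz and Klemm \cite{HKK} conjectured that the analogues of $\sZ_k$ for any elliptic Calabi--Yau $3$-fold are meromorphic Jacobi forms. In that setting, Oberdieck and Shen \cite{OS} proved the elliptic transformation law for reduced base classes, and Oberdieck and Pixton \cite{OP} proved the holomorphic anomaly equation in the Gromov--Witten theory of the rational elliptic surface.

In the refined case, Huang, Klemm and Poretschkin \cite{HKP} proposed a modular anomaly equation, and the elliptic genera were computed from a 2d gauge theory in \cite{KKLPV}. Gu, Huang, Kashani-Poor and Klemm \cite{GHKK} conjectured that $\sZ_k$ is a Jacobi form in $(m, \ep_1, \ep_2)$ with an explicit index and denominator. Here $\ep_1 + \ep_2$ is an equivariant parameter. Unlike $\ep_1 - \ep_2$, it does not record a Chern class of a sheaf, so the derived equivalences used in \cite{OS} do not directly explain its elliptic transformation law.

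\subsection{Main result(s)}

\subsubsection{} \label{thm:main}

The main result of this paper is a proof of this conjecture.\footnote{It is also proposed in \cite{GHKK} that the numerator is a polynomial in a specific list of Jacobi forms. We do not consider that question, nor the comparison with the gauge theory formula of \cite{KKLPV}.}

\begin{theorem}
For every $k \ge 1$ there is a $W(E_8)$-invariant weak Jacobi form $\phi_k(\tau, m, \ep_1, \ep_2)$ of weight $4k$ for the lattice $E_8 \oplus \bZ^2$ such that
\[ \sZ_k = \frac{\phi_k}{\eta^{12k} \prod_{j=1}^k \vartheta(j\ep_1) \vartheta(j\ep_2)}, \]
where the rhs is expanded first in $p$ and then in $q$. The Jacobi form $\eta^{12k} \sZ_k$ has index
\[ I_k \coloneqq k (m,m) - k(\ep_1^2 + \ep_2^2) + k(k-1) \ep_1 \ep_2. \]
Moreover $\phi_1 = \Theta$, and all other $\sZ_k$ are uniquely determined by the recursion \eqref{eq:recursion}.
\end{theorem}

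\subsubsection{}

The geometric input is Theorem~\ref{thm:bilinear}, proved in section~\ref{sec:framed}. It is a bilinear relation for $\sZ$ when $-K$ is nef. We count rank-$2$ sheaves on a compactification of $X$, framed at infinity by $\cO \oplus \cO(D)$. For suitable $D$ the count does not depend on the framing weight, and the relation compares its limits in the two attracting chambers of the framing torus.

Rigidity arguments of this kind, and the expectation that rank $2$ corresponds to the $A_1$ surface, are due to Nekrasov and Okounkov \cite{NO}. Independence of framing weights was used for points on $\bC^3$ in \cite{FMR}. We exclude poles by the criterion of Arbesfeld \cite{Arb}. The symmetric obstruction theory on such framed sheaves was noticed by Oprea \cite{Opr}.

Our relations resemble the blow-up equations of Nakajima and Yoshioka \cite{NY} and, more closely, the relations among quantum $q$-Painlev\'e tau functions in \cite{BGM}. Blow-up equations for refined topological strings were conjectured in \cite{HSW}, and for the E-string also in \cite{GHKK, GHKSW}. Zhao \cite{Zhao} recently proved them for stable pairs on the local Hirzebruch surfaces $\mathbb{F}_0$, $\mathbb{F}_1$ and $\mathbb{F}_2$, and formulated stable pair conjectures for the half K3. We do not use any of these equations.

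\subsubsection{}

In section~\ref{sec:jacobi} we apply the relation to the half K3, with $D$ a root. The resulting equations have theta functions as coefficients and determine every $\sZ_k$ from $\sZ_1$. The Jacobi property follows from this uniqueness.

The equations do not detect a rescaling of $\Phi$ by a function of $\kappa$ and $p$. To remove this ambiguity we need a vanishing result for classes which meet a $(-1)$-curve negatively. It is proved beforehand, in section~\ref{sec:exceptional}, from the same bilinear relation and a positivity argument.

\section{Framed sheaves} \label{sec:framed}

\subsection{The threefold}

\subsubsection{}

Let $S$ be a smooth projective rational surface. The torus $\sT$ acting on $X$ is either $\bC^\times_\kappa$ or, if $S$ is toric, the product of $\bC^\times_\kappa$ with the torus of $S$. The latter has coordinates $t_1, t_2$ and acts on $X$ by its canonical lift, so that $\det T_X = \kappa$ in both cases.

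Virtual tangent weights come in pairs $v - \kappa/v$. The contribution of such a pair to the localization of $\hat\cO^{\vir}$ is
\begin{equation} \label{eq:pair}
-\kappa^{1/2} \, \frac{1 - v/\kappa}{1 - v}.
\end{equation}
It tends to $-\kappa^{1/2}$ as $v \to 0$ and to $-\kappa^{-1/2}$ as $v \to \infty$. Let
\[ [n] \coloneqq \frac{\kappa^{n/2} - \kappa^{-n/2}}{\kappa^{1/2} - \kappa^{-1/2}}, \qquad [n]_+ \coloneqq [\max(n, 0)]. \]

\subsubsection{} \label{sec:facts}

We use the following known facts.
\begin{enumerate}[label=(\alph*)]
\item The $\bC^\times_\kappa$-equivariant invariants of stable pairs and of Hilbert schemes are unchanged under deformations of $S$. For toric $S$ they are the values at $t_1 = t_2 = 1$ of the fully equivariant invariants. Both statements hold because $\bC^\times_\kappa$-fixed loci are proper.

\item If $\sZ_{\mathsf{DT}}$ is defined like $\sZ$ using the Hilbert schemes $\Hilb_{n,\beta}(X)$, then $\sZ_{\mathsf{DT}} = \sZ \cdot \sZ_{\mathsf{DT}}|_{Q=0}$. This is proved in \cite{KLT} for toric $X$, and follows for all $S$ by (a).

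\item For toric $S$, the series $\sZ$ is a sum, over partitions attached to the invariant curves of $S$, of products of vertex factors $\sV$ and edge factors $\sE$ \cite{MNOP, NO}. These factors lie in $\bQ(t_1, t_2, \kappa^{1/2})((q))$ and depend only on the adjacent partitions and the local torus weights. An edge with normal bundle $\cO \oplus \cO(-2)$ has the factor
\begin{equation} \label{eq:edge}
\sE_\lambda = q^{\chi(\lambda)} e_\lambda(t_1, t_2, \kappa^{1/2}), \qquad e_\lambda(t_1, t_2, 1) = 1,
\end{equation}
where $\chi(\lambda) \in \bZ$. The value of $e_\lambda$ at $\kappa^{1/2} = 1$ is the sign formula \cite[Theorem 2]{MNOP}.

\item If $\sigma \subset S$ is a $(-1)$-curve, the multiples of $\sigma$ contribute the partition function of the resolved conifold \cite{IKV, NO}:
\[ \sZ_\sigma = \prod_{n \ge 1} \prod_{v \in [n]} (1 - Q^\sigma q^n v), \]
where $v$ runs over the $n$ monomials in $[n]$.
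\end{enumerate}

\subsection{The bilinear relation}

\subsubsection{}

For the rest of section~\ref{sec:framed}, assume that $-K$ is nef.

\begin{definition}
A class $D \in \Pic(S)$ is {\it admissible} if:
\begin{itemize}
\item $H^1(S, \cO(\pm D + jK)) = 0$ for all $j \ge 1$;
\item either $|K \cdot D| < K^2$, or $K \cdot D = H \cdot D = 0$ for some ample $H$.
\end{itemize}
\end{definition}

For $L \in \Pic(S)$, let $v^L Q$ denote the substitution $Q^\beta \mapsto v^{L \cdot \beta} Q^\beta$. Let $\chi_L(\rho)$ be the polynomial in $\rho$ which equals $\sum_{j=1}^\rho \chi(\cO_S(L + jK))$ for $\rho \ge 0$. Given $D$ and $\rho \in \bZ$, set
\begin{gather*}
L_1 \coloneqq -\rho K, \qquad L_2 \coloneqq D + \rho K, \qquad L \coloneqq L_2 - L_1, \\
\gamma_\rho \coloneqq -\rho D - \rho^2 K, \qquad a_\rho \coloneqq -\chi_0(-\rho) - \chi_D(\rho), \qquad b_\rho \coloneqq \chi_D(2\rho), \\
\sP^\pm_\rho \coloneqq \sZ\left(q\kappa^{\mp 1/2}, q^{L_1} \kappa^{\pm L/2} Q\right) \sZ\left(q\kappa^{\pm 1/2}, q^{L_2} \kappa^{\pm L/2} Q\right).
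\end{gather*}

\subsubsection{} \label{thm:bilinear}

\begin{theorem}[Bilinear relation]
If $D$ is admissible then, $\sT$-equivariantly,
\begin{equation} \label{eq:bilinear}
\sum_{\rho \in \bZ} q^{a_\rho} Q^{\gamma_\rho} \left( (-\kappa^{1/2})^{-b_\rho} \sP^+_\rho - (-\kappa^{1/2})^{b_\rho} \sP^-_\rho \right) = 0.
\end{equation}
\end{theorem}

\begin{example}
Let $S = \bP^2$ and let $D$ be a line. The known refined invariants \cite{CKK} say that $\sZ$ is the plethystic exponential of $-([3]Q - [6]Q^2 + \cdots) \sum_{n \ge 1} [n] q^n$. In the coefficient of $Q^2$ in \eqref{eq:bilinear}, the term $\rho = 0$ gives $q(\kappa^3 - \kappa^{-3})$. This is canceled by the term $\rho = 1$, for which $a_1 = 1$ and $b_1 = 6$.
\end{example}

\subsection{Rigidity}

\subsubsection{} \label{sec:sums}

Let $Y = X \sqcup S_\infty$ be the $\bP^1$-bundle over $S$ compactifying $X$, and let $\iota\colon S \to Y$ be the zero section. The divisor $S_\infty$ has normal bundle $-K$, and $K_Y = \kappa^{-1} \cO(-2S_\infty)$. We omit pullbacks from $S$ to $Y$ from the notation. Let $M \coloneqq \cO_Y \oplus \cO_Y(D)$, with any linearization of $\cO(D)$.

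A {\it framed sheaf} is a torsion-free sheaf $E$ on $Y$, locally free along $S_\infty$, with an isomorphism $E|_{S_\infty} \cong M|_{S_\infty}$. Fix a class $\xi \in K(S)$ of rank $0$, and consider only framed sheaves of numerical class $[M] - \iota_*\xi$.

If such a sheaf is a direct sum compatibly with the framing, it has the form
\begin{equation} \label{eq:sum}
E = E_1 \oplus E_2 = \cI_1(-\rho S) \oplus \cI_2(D + \rho S), \qquad \cI_i \in \Hilb_{n_i, \beta_i}(X).
\end{equation}
Since $\cO(S)|_S = \cO(K)$, the discrete data satisfy
\begin{equation} \label{eq:class}
c_1(\xi) = \gamma_\rho + \beta_1 + \beta_2, \qquad \chi(\xi) = a_\rho + (n_1 + L_1 \cdot \beta_1) + (n_2 + L_2 \cdot \beta_2).
\end{equation}
The degree of $\gamma_\rho$ against an ample class tends to $+\infty$ with $|\rho|$. So there is an integer $N$, depending only on $\xi$, with $|\rho| \le N$. It follows that \eqref{eq:class} has only finitely many solutions with non-empty Hilbert schemes.

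\subsubsection{} \label{sec:moduli}

Polarize $Y$ by $S_\infty + \varepsilon H$, where $H$ is ample on $S$ and $\varepsilon > 0$ is rational. In the second case of admissibility, take $H$ orthogonal to $D$. Then
\[ \deg S = \varepsilon^2 H^2, \qquad \deg S_\infty = (\varepsilon H - K)^2, \qquad \deg D = (2\varepsilon H - K) \cdot D. \]
By admissibility, we can fix $\varepsilon$ so small that $|\deg D| + 2N \deg S < \deg S_\infty$. If a framed sheaf $E$ is contained in $M(NS)$, then each of its rank-$1$ subsheaves $E'$ satisfies
\[ \deg E' \le \max(0, \deg D) + N \deg S < \tfrac12(\deg E + \deg S_\infty). \]
Hence rank-$1$ subsheaves of the kernel $E(-S_\infty)$ of the framing have degree less than $\frac12(\deg E - \deg S_\infty)$. These inequalities imply that $E$ is a stable framed module in the sense of Huybrechts and Lehn, with slope parameter $\deg S_\infty$.

Stable framed modules have a fine quasi-projective moduli space \cite{HL}. Let $\cM$ be its open subscheme of framed sheaves of our class. It carries an action of $\sT \times \bC^\times_u$, where $\bC^\times_u$ scales the second summand of $M$.

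\subsubsection{}

Stable framed modules have no non-trivial automorphisms, so $\Hom(E, E(-S_\infty)) = 0$. By Serre duality, $\Ext^3(E, E(-S_\infty)) = 0$ as well. The scheme $\cM$ is open in the truncation of a fiber of the restriction map between the derived stacks of perfect complexes on $Y$ and on $S_\infty$. It therefore has an equivariant perfect obstruction theory (see \cite{STV}, and cf. \cite{Opr}) with
\[ T^{\vir} = -\chi(E, E(-S_\infty)). \]
Write the universal sheaf in K-theory as $U - V(-S_\infty)$, with $U$ and $V$ pulled back from $S \times \cM$. Serre duality gives $T^{\vir} = P - \kappa P^\vee$ for $P \coloneqq \chi_S(V, U)$. Hence $\kappa^{\rk P/2} \det P^\vee$ is a square root of $K_{\vir}$, and $\hat\cO^{\vir}$ is defined on $\cM$.

\subsubsection{} \label{lem:proper}

\begin{lemma}
Let $\psi$ be a cocharacter of $\bC^\times_\kappa \times \bC^\times_u$ whose first component is non-trivial. Then $\cM^\psi$ is proper.
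\end{lemma}

\begin{proof}
Let $E \in \cM^\psi$, so that $E$ is $\psi$-equivariant. Every orbit in $Y \setminus S = \tot(-K)$ has a limit point in $S_\infty$. Hence $E$ is locally free on $Y \setminus S$.

The pushforward to $S$ of $\mathcal{H}om(M, E)|_{Y \setminus S}$ is graded by $\psi$. Its weight-zero part has a finite filtration by order of vanishing along $S_\infty$, and the graded pieces are the weight-zero parts of $\mathcal{E}nd(M) \otimes \cO(jK)$ for $j \ge 0$. For $j \ge 1$ the diagonal blocks have non-zero weight, and the off-diagonal blocks have no $H^1$ by admissibility. So the framing extends to an invariant map $M \to E$ on $Y \setminus S$. This map is an isomorphism along $S_\infty$, and therefore on all of $Y \setminus S$.

Thus $E \subset M(N'S)$ for some $N'$, with quotient supported on $S$. Take the image of $E$ in either summand of $M(N'S)$ and the intersection of $E$ with the other summand. Their direct sum is a sheaf \eqref{eq:sum} of the same class as $E$. The bound $|\rho| \le N$, applied to both projections, shows that $E \subset M(NS)$.

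Conversely, consider the $\psi$-fixed quotients of $M(NS)$ which are supported on $S$ and whose kernels have our class. They form a closed subset of a projective Quot scheme, and their kernels lie in $\cM$ by section~\ref{sec:moduli}. So $\cM^\psi$ is the image of a projective scheme.
\end{proof}

\subsubsection{}

\begin{proof}[Proof of Theorem~\ref{thm:bilinear}]
By Lemma~\ref{lem:proper}, the invariant $\chi(\cM, \hat\cO^{\vir})$ is defined by localization. It is a rational function whose denominator is a product of factors $1 - v$ for characters $v$.

Suppose $v$ involves $u$. Then $v$ is trivial on some cocharacter $\psi$ as in the lemma. Expand the rational function as a series in the direction $\psi$. By localization to the proper scheme $\cM^\psi$, every coefficient of this series is a Laurent polynomial. So there is no pole along any component of $\{v = 1\}$; this is the criterion of \cite{Arb}. Hence $\chi(\cM, \hat\cO^{\vir})$ is a Laurent polynomial in $u$.

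The $\bC^\times_u$-fixed locus consists of the sheaves \eqref{eq:sum}, all of which are stable. It is a disjoint union of products of two Hilbert schemes, by \cite[Theorem 2.7]{PT}. Since $\chi(\cO_Y(-S_\infty)) = 0$, the fixed part of $T^{\vir}$ is the sum of the usual virtual tangent bundles of the Hilbert schemes. It therefore induces the usual virtual structure sheaves \cite{Tho}. The moving part is $\cN - \kappa \cN^\vee$, where $\cN \coloneqq -\chi(E_1, E_2(-S_\infty))$ has a single non-zero $u$-weight and
\[ \rk \cN = -b_\rho + n_2 - n_1 + L \cdot (\beta_1 + \beta_2). \]
By \eqref{eq:pair}, the two limits $u^{\pm 1} \to 0$ of $\chi(\cM, \hat\cO^{\vir})$ exist, and they are
\[ \sum (-\kappa^{1/2})^{\pm \rk \cN} \prod_{i=1,2} \chi\left(\Hilb_{n_i, \beta_i}(X), \hat\cO^{\vir}\right), \]
summed over the solutions of \eqref{eq:class}. A bounded Laurent polynomial is constant, so these two sums are equal.

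The number $D \cdot \gamma_\rho$ is even, and therefore $\rk \cN \equiv b_\rho + n_1 + n_2 + D \cdot c_1(\xi)$ modulo $2$. Multiply the equality by $(-1)^{D \cdot c_1(\xi)} q^{\chi(\xi)} Q^{c_1(\xi)}$ and sum over $\xi$. The result is \eqref{eq:bilinear} for $\sZ_{\mathsf{DT}}$. The degree-$0$ factors in fact~\ref{sec:facts}(b) are the same in every term and can be canceled.
\end{proof}

\section{Exceptional curves} \label{sec:exceptional}

\subsection{A vanishing result}

\subsubsection{} \label{prop:vanishing}

\begin{proposition}
Let $S$ be a smooth projective toric surface and $\sigma \subset S$ a $(-1)$-curve. Then, $\sT$-equivariantly, $\sZ/\sZ_\sigma$ involves only classes $\beta$ with $\beta \cdot \sigma \ge 0$.
\end{proposition}

This is what one expects from the flop of $\sigma$. A related polynomiality, for the resolved conifold with parallel legs, is proved in \cite{KOO}. We first prove the proposition for one surface, and then show that this case implies all the others.

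\subsection{One toric surface}

\subsubsection{}

Let $S_\square$ be the blow-up of $\bP^1 \times \bP^1$ at its four fixed points. Its toric boundary is a cycle in which the exceptional curves $\sigma = \sigma_1, \ldots, \sigma_4$ alternate with four $(-2)$-curves. So $-K$ is nef, and $K^2 = 4$. Let $H_1, H_2$ be the classes of the two rulings, and let
\begin{equation} \label{eq:three-classes}
D \in \{\sigma, \; H_1 - \sigma, \; H_2 - \sigma\}.
\end{equation}
Then $K \cdot D = -1$ and $D \cdot \sigma = \pm 1$.

Each $D$ is either a $(-1)$-curve or the union of a $(-1)$-curve and an adjacent $(-2)$-curve. It follows that $H^1(\cO(\pm D)) = 0$. For $j \ge 1$, the class $\pm D - jK$ has positive degree on a smooth anticanonical curve, so $H^1(\cO(\pm D - jK)) = 0$ by induction on $j$. By Serre duality, $D$ is admissible. For $\rho \neq 0$, the class $\gamma_\rho$ is effective and is not a multiple of $\sigma$.

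\subsubsection{} \label{lem:square}

\begin{lemma}
Proposition~\ref{prop:vanishing} holds for $S_\square$.
\end{lemma}

\begin{proof}
Call a series {\it good} if it involves only classes with $\beta \cdot \sigma \ge 0$. Write $\sZ = \sZ_\sigma \sZ'$, and set $\ell_i \coloneqq L_i \cdot \sigma$. The two factors $\sZ_\sigma$ contribute $\prod_n \prod_v (1 - Q^\sigma q^n v)$ to $\sP^+_\rho$, where $v$ runs over the monomials in
\[ \kappa^{-B/2} [A]_+ + \kappa^{A/2} [B]_+, \qquad A \coloneqq n - \ell_1, \quad B \coloneqq n - \ell_2. \]
We have $\kappa^{-B/2}[A] + \kappa^{A/2}[B] = [A+B]$. So the displayed expression equals $[A+B]_+$ if $AB \ge 0$, and otherwise exceeds it by a sum of $\min(|A|, |B|)$ monomials. Note that $A + B = 2n - D \cdot \sigma$ does not depend on $\rho$. The total number of excess monomials is
\[ \tfrac14\left((\ell_2 - \ell_1)^2 - 1\right) = \gamma_\rho \cdot \sigma. \]
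The same holds for $\sP^-_\rho$ with $\kappa$ inverted.

After removing a common factor, \eqref{eq:bilinear} therefore becomes a relation for $\sZ'$ in which $Q^{\gamma_\rho}$ is multiplied by polynomials in $Q^\sigma$ of degree $\gamma_\rho \cdot \sigma$. These coefficients are good, and they equal $1$ for $\rho = 0$.

Measure degrees by the pullback of an ample class from the contraction of $\sigma$. Then $\sZ' - 1$ has only terms of positive degree, and so do the coefficients with $\rho \neq 0$. Suppose $\sZ'$ has a non-zero term $f(q) Q^\beta$ with $\beta \cdot \sigma < 0$, and take one of minimal degree. In the relation, only the linear terms with $\rho = 0$ contribute to $Q^\beta$. With $d \coloneqq D \cdot \beta$, they give
\[ f(q\kappa^{-1/2}) \left(\kappa^{d/2} - q^d \kappa^{-d/2}\right) + f(q\kappa^{1/2}) \left(q^d \kappa^{d/2} - \kappa^{-d/2}\right) = 0. \]
This implies that $q^{-d}(1 - q^d\kappa^{d/2})(1 - q^d\kappa^{-d/2}) f(q)$ is invariant under $q \mapsto q\kappa$, and hence independent of $q$. So if $d \neq 0$, the Laurent series $f$ has order exactly $|d|$.

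Compare this conclusion for the three classes \eqref{eq:three-classes}. Since $H_i \cdot \beta \ge 0$, we get $H_1 \cdot \beta = H_2 \cdot \beta = 0$, so $\beta$ is a combination of the disjoint curves $\sigma_i$. But such classes contribute $\sZ_{\sigma_2} \sZ_{\sigma_3} \sZ_{\sigma_4}$ to $\sZ'$, which is good. This is a contradiction.
\end{proof}

\subsection{Positivity}

\subsubsection{}

In any toric surface, let $\nu$ be the partition on $\sigma$ and let $\lambda, \mu$ be the partitions on its two neighbors. Then $\beta \cdot \sigma = |\lambda| + |\mu| - |\nu|$. Collect the edge $\sigma$ and its two vertices into {\it corner} factors $\sC^j_{\lambda\mu}$, defined by
\[ \frac{1}{\sZ_\sigma} \sum_\nu Q^{(|\nu| - |\lambda| - |\mu|)\sigma} \, \sV_{\lambda\nu} \sE_\nu \sV_{\nu\mu} = \sum_{j \in \bZ} Q^{j\sigma} \, \sC^j_{\lambda\mu}(t_1, t_2). \]
Here $t_1, t_2$ are the tangent weights at the point to which $\sigma$ contracts. The corner factors do not depend on the rest of the surface, so it suffices to show that $\sC^j_{\lambda\mu} = 0$ for $j \ge 1$. The argument is a form of reflection positivity.

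\subsubsection{}

\begin{proof}[Proof of Proposition~\ref{prop:vanishing}]
We begin with an observation. Let $A_i \in \bQ(t_1, t_2, \kappa^{1/2})((q))$ be finitely many series, and let each $\sE_i$ be a product of factors \eqref{eq:edge}. Then
\begin{equation} \label{eq:positivity}
\sum_i \sE_i \, A_i(t_1, t_2) A_i(t_1^{-1}, t_2) = 0 \quad \Longrightarrow \quad \text{all } A_i = 0.
\end{equation}
Indeed, otherwise the lowest order in $q$ gives a non-empty vanishing sum $\sum e_i \, a_i(t_1, t_2) a_i(t_1^{-1}, t_2)$, with non-zero rational functions $a_i$ and with $e_i = 1$ at $\kappa^{1/2} = 1$. Evaluate it at a general point where $|t_1| = 1$, where $t_2$ is real, and where $\kappa^{1/2}$ is real and close to $1$. The sum becomes $\sum e_i |a_i|^2$, which has positive real part. This proves \eqref{eq:positivity}. The same statement holds with the roles of $t_1$ and $t_2$ exchanged.

Now fix $j \ge 1$. On $S_\square$, put $\lambda, \lambda'$ on the two horizontal $(-2)$-curves. The left vertical $(-2)$-curve, in degree $b$, contributes together with its two corners
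\[ \sA^b_{\lambda\lambda'}(t_1, t_2) \coloneqq \sum_{|\mu| = b} \sE_\mu \, \sC^j_{\lambda\mu}(t_1, t_2) \, \sC^j_{\lambda'\mu}(t_1, t_2^{-1}). \]
The reflection of the first $\bP^1$ lifts to $X$, and shows that the right half contributes the same series with $t_1$ inverted. By Lemma~\ref{lem:square}, the coefficient of $Q^{aH_1 + bH_2 + j\sum_i \sigma_i}$ in $\sZ/\prod_i \sZ_{\sigma_i}$ is zero. That is,
\[ \sum_{|\lambda| + |\lambda'| = a} \; \sum_{b_1 + b_2 = b} \sE_\lambda \sE_{\lambda'} \, \sA^{b_1}_{\lambda\lambda'}(t_1, t_2) \, \sA^{b_2}_{\lambda\lambda'}(t_1^{-1}, t_2) = 0 \]
for all $a$ and $b$.

Fix $a$. If $b_1$ were minimal with some $\sA^{b_1}_{\lambda\lambda'} \neq 0$, then the equation for $b = 2b_1$ would contradict \eqref{eq:positivity}. So all $\sA^b_{\lambda\lambda'}$ vanish. Finally, apply \eqref{eq:positivity} in the variable $t_2$ to the equation $\sA^b_{\lambda\lambda} = 0$. This gives $\sC^j_{\lambda\mu} = 0$.
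\end{proof}

\section{Jacobi forms} \label{sec:jacobi}

\subsection{The equations}

\subsubsection{} \label{sec:general}

We return to the half K3 and the notation of section~\ref{sec:variables}. By deformation invariance, we may take the nine points to be very general. Then $F$ is a smooth cubic and $\Pic(S) \to \Pic(F)$ is injective. So $F$ is nef, and it is the only irreducible curve orthogonal to $F$. We record four properties of this surface.
\begin{enumerate}[label=(\roman*)]
\item Since $K|_F$ is not torsion, every complete curve in $X$ lies in $S$. Hence $\Pairs_{n,\beta}(X)$ is proper, and the coefficients of $\sZ$ are Laurent polynomials in $\kappa^{1/2}$.

\item The series $\sZ_{\mathrm{fib}}$ involves only multiples of $F$. The class $\sigma + F$ is nef and $\sigma + 2F$ is ample. So $p^{k/2} \sZ_k$ is a power series in $p$, with finitely many $\lambda$ in each order.

\item Let $\alpha \in E_8$ be a root and $j \in \{0, 1\}$. Then $D = -\alpha + jK$ is admissible. Indeed, for $l \in \bZ$ each $\cO(\pm\alpha + lK)$ has $\chi = h^0 = h^2 = 0$. For the ample class take $H = \sigma' + 2F$, where $\sigma'$ is a $(-1)$-curve orthogonal to $D$. One can use $\sigma' = \sigma + j(\alpha' + F)$ for a root $\alpha'$ with $(\alpha, \alpha') = 1$.

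\item The surface deforms to a toric one in which $\sigma$ is still a $(-1)$-curve. So the conclusion of Proposition~\ref{prop:vanishing} holds for $S$.
\end{enumerate}

\subsubsection{}

Permutations of the nine points and quadratic Cremona transformations generate the affine Weyl group $W(E_8) \ltimes E_8$. By deformation invariance, this group preserves $\sZ$. For $\beta = k\sigma + nF + \lambda$, it preserves $k$ and $\beta^2$, and the translations act on $\lambda$ by adding elements of $kE_8$. Moreover $n - k/2 = (\beta^2 + (\lambda,\lambda))/2k$.

It follows that $\sZ_k$ is a $W(E_8)$-invariant element of $\Th_k \otimes \bK$. Here $\Th_k$ is the space of level-$k$ theta functions, with basis
\[ \sum_{\lambda \in \mu + kE_8} p^{(\lambda,\lambda)/2k} \ee((\lambda, m)), \qquad \mu \in E_8/kE_8, \]
and $\bK \coloneqq \bigcup_N \bC(\kappa^{1/N})((q^{1/N}))((p^{1/N}))$.

We also need the functions $\theta_j(x) \coloneqq \sum_{r \in \bZ + j/2} p^{r^2} \ee(rx)$ for $j \in \{0,1\}$. They satisfy the classical identity
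\begin{equation} \label{eq:det}
\theta_0(x) \theta_1(x') - \theta_1(x) \theta_0(x') = C(\tau) \, \vartheta\left(\tfrac{x + x'}{2}\right) \vartheta\left(\tfrac{x - x'}{2}\right)
\end{equation}
with $C(\tau)$ nowhere zero. Given a root $\alpha$, write $x \coloneqq (\alpha, m)$. Then
\begin{equation} \label{eq:branching}
\Theta(m) = \theta_0(x) \Theta_0(m^\perp) + \theta_1(x) \Theta_1(m^\perp),
\end{equation}
where $\Theta_0, \Theta_1$ are linearly independent functions of the component $m^\perp$ orthogonal to $\alpha$.

\subsubsection{}

In \eqref{eq:bilinear}, write $q = \ee(s)$ and $\kappa = \ee(w)$, and set $a \coloneqq \frac{s - w}{2}$ and $b \coloneqq \frac{s + w}{2}$. The two partition functions which occur there have coefficients
\[ f_k(m) \coloneqq \sZ_k(\tau, m, s, w - s), \qquad g_k(m) \coloneqq \sZ_k(\tau, m, s + w, -s). \]
Let $f(\Phi, m) \coloneqq \sum_k \Phi^k f_k(m)$, and define $g(\Phi, m)$ similarly.

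For $D = -\alpha + jK$ we have $a_\rho = \rho$, $b_\rho = 0$ and $\gamma_\rho = \rho\alpha + (\rho^2 + j\rho)F$. The factors $\sZ_{\mathrm{fib}}$ cancel because $L_i \cdot F = 0$. Put $r = \rho + j/2$, and substitute $\Phi \mapsto \ee(js/2)\Phi$ and $m \mapsto m - s\alpha/2$. Then \eqref{eq:bilinear} becomes
\begin{multline} \label{eq:symmetric}
\sum_{r \in \bZ + j/2} p^{r^2} \ee(rx) \Big( f(\ee(2ra)\Phi, m - a\alpha) \, g(\ee(-2rb)\Phi, m + b\alpha) \\
- f(\ee(-2ra)\Phi, m + a\alpha) \, g(\ee(2rb)\Phi, m - b\alpha) \Big) = 0.
\end{multline}
Its coefficient of $\Phi^k$ is
\begin{multline} \label{eq:coefficient}
\sum_{i + l = k} \Big( \theta_j(x + 2ia - 2lb) f_i(m - a\alpha) g_l(m + b\alpha) \\
- \theta_j(x - 2ia + 2lb) f_i(m + a\alpha) g_l(m - b\alpha) \Big) = 0.
\end{multline}

View \eqref{eq:coefficient} for $j = 0, 1$ as a vector, and take its determinant with the vector $(\theta_j(x + 2kb))_j$ using \eqref{eq:det}. Then replace $m$ by $m - b\alpha$, and finally $\alpha$ by $-\alpha$. With $y \coloneqq (\alpha, m) + s + w$, the result is
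\begin{multline} \label{eq:recursion}
\sum_{i + l = k} \Big( \vartheta(y - is) \vartheta(kw + ls) f_i(m + s\alpha) g_l(m) \\
- \vartheta(y - kw - ls) \vartheta(is) f_i(m + w\alpha) g_l(m + (s + w)\alpha) \Big) = 0.
\end{multline}
The terms involving $f_k$ and $g_k$ are $\sD_\alpha f_k + \vartheta(y) \vartheta(k(s+w)) g_k(m)$, where
\[ \sD_\alpha h \coloneqq \vartheta(y - ks) \vartheta(kw) h(m + s\alpha) - \vartheta(y - kw) \vartheta(ks) h(m + w\alpha). \]

\subsubsection{} \label{sec:degree-one}

Since $\Th_1$ is spanned by $\Theta$, we can write $\sZ_1 = c_1(\ep_1, \ep_2) \Theta$ with $c_1 \in \bK$. By \eqref{eq:det} and \eqref{eq:branching}, equation \eqref{eq:coefficient} for $k = 1$ says that
\[ c_1(s, w - s) \vartheta(s - w) = c_1(s + w, -s) \vartheta(s + w). \]
So $c_1 \vartheta(\ep_1) \vartheta(\ep_2)$ is invariant under $q \mapsto q\kappa$, and hence independent of $q$. We conclude that
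\[ \sZ_1 = c \, \frac{\Theta(m)}{\eta^{12} \vartheta(\ep_1) \vartheta(\ep_2)}, \qquad c \in 1 + p \, \bQ[\kappa^{\pm 1/2}][[p]], \]
where the constant term of $c$ is read off from $\sZ_\sigma$.

The equations above are preserved by $\sZ_k \mapsto c^{-k} \sZ_k$. {\it From now on, $\sZ_k$ denotes the rescaled series $c^{-k} \sZ_k$.} Its coefficients are still Laurent polynomials in $\kappa^{1/2}$. We prove Theorem~\ref{thm:main} for the rescaled series, and then show in section~\ref{sec:normalization} that $c = 1$.

\subsection{Uniqueness}

\subsubsection{} \label{lem:unique}

Let $\Theta^{(k)}(m) \coloneqq \Theta(k\tau; km)$. Its multiples are the only elements of $\Th_k$ which are invariant under translation by $\frac1k E_8$.

\begin{lemma}
Fix $k \ge 2$, $\tau \in \bH$, and $w \in \bC$ with $\vartheta(kw) \neq 0$. For $s$ outside a discrete subset of $\bC$, the only $h \in \Th_k$ for which $\sD_\alpha h / \vartheta(y)$ is independent of the root $\alpha$ is $h = 0$.
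\end{lemma}

\begin{proof}
The conditions on $h$ are linear, with coefficients which are entire in $s$. So if the lemma fails, there is a holomorphic family of solutions $h_s$ near $s = 1/k$ with $h \coloneqq h_{1/k} \neq 0$.

At $s = 1/k$ the condition says that $h(m + \alpha/k)$ is independent of $\alpha$. Differences of roots generate $E_8$, so we may assume $h = \Theta^{(k)}$. Now differentiate in $s$ at $s = 1/k$. We get
\begin{equation} \label{eq:first-order}
\dot h(m + \alpha/k) - G(m) = U_\alpha(m)
\end{equation}
for a meromorphic function $G$ independent of $\alpha$, where
\[ U_\alpha(m) \coloneqq -\partial_\alpha h(m) + k \frac{\vartheta'(y)}{\vartheta(y)} h(m) + k \frac{\vartheta'(0) \vartheta(y - kw)}{\vartheta(kw) \vartheta(y)} h(m + w\alpha). \]

All these functions are $E_8$-periodic. Decompose them under translation by the finite group $\frac1k E_8/E_8$, whose characters are the $\lambda \in E_8/kE_8$. Since $h$ is invariant and $y$ depends on $m$ only through $(\alpha, m)$, only multiples of $\alpha$ occur in $U_\alpha$.

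Let $\lambda = n\alpha$ with $0 < n < k$. Choose roots $\alpha', \alpha''$ with $(\alpha, \alpha') = 0$ and $(\alpha, \alpha'') = 1$. Each of them spans a primitive sublattice together with $\alpha$, so $\lambda$ is not a multiple of $\alpha'$ or of $\alpha''$ modulo $k$. Equation \eqref{eq:first-order} for these two roots then gives
\[ \dot h^\lambda = G^\lambda = \ee(n/k) \, \dot h^\lambda. \]
So $\dot h^\lambda = G^\lambda = 0$, and hence $U_\alpha^\lambda = 0$. Thus $U_\alpha$ is invariant under $\frac1k E_8$.

The equation $U_\alpha(m + \alpha''/k) = U_\alpha(m)$ is a linear relation between $h(m)$ and $h(m + w\alpha)$ whose coefficients are functions of $x$. The coefficient of $h(m)$ is non-zero, because $\vartheta'/\vartheta$ does not have period $1/k$. So $h(m + w\alpha)/h(m)$ depends only on $x$. By \eqref{eq:branching}, the vectors $(\theta_j(k\tau; kx + 2kw))_j$ and $(\theta_j(k\tau; kx))_j$ are then proportional for all $x$. By \eqref{eq:det} this forces $kw \in \bZ + k\tau\bZ$, contradicting $\vartheta(kw) \neq 0$.
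\end{proof}

\subsubsection{} \label{prop:jacobi}

Let $\cR$ be the ring of holomorphic functions on $\bH \times \bC^2$ whose Fourier expansions lie in $\bC[q^{\pm 1/N}, \kappa^{\pm 1/N}]((p^{1/N}))$ for some $N$. Expansion first in $p$ and then in $q$ embeds its fraction field $\cF$ into $\bK$.

\begin{proposition}
The series $\sZ_k$ lies in $\Th_k \otimes \cF$, and $\eta^{12k} \sZ_k$ is a meromorphic Jacobi form of weight $6k$ and index $I_k$.
\end{proposition}

\begin{proof}
This holds for $k = 1$, so let $k \ge 2$ and use induction. Take Fourier coefficients in $m$ of \eqref{eq:recursion}, for all roots $\alpha$. This gives an inhomogeneous linear system over $\cF$ for the finitely many coordinates of $f_k$ and $g_k$, which we treat as independent unknowns. By Lemma~\ref{lem:unique} it has full column rank. So its solution over $\bK$ is unique and is defined over $\cF$.

Multiply \eqref{eq:recursion} by $\eta^{12k}$, and assign to each $\eta^{12i} \sZ_i$ the weight $6i$ and the index $I_i$. Then every term has weight $6k - 2$. A direct computation using $(\alpha, \alpha) = 2$ shows that every term has index
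\[ k(m,m) + y^2 - k(s^2 + sw + w^2) + k^2 w(s + w). \]
Apply a modular or elliptic transformation in $(\tau, m, s, w)$ to $\eta^{12k} f_k$ and $\eta^{12k} g_k$, and divide by the assigned automorphy factors. The resulting functions are still level-$k$ theta functions of $m$. By the induction hypothesis they solve the same linear system. By uniqueness they are unchanged.
\end{proof}

\subsection{Poles}

\subsubsection{} \label{lem:poles}

View $\sZ_k$ as a $\Th_k$-valued meromorphic function of $(\tau, \ep_1, \ep_2)$. Its polar divisor descends to $\cE \times_{\bH} \cE$, where $\cE \to \bH$ is the family of curves $\bC/(\bZ + \tau\bZ)$.

\begin{lemma}
Every component of the polar divisor of $\sZ_k$ is $\{\ep_1 = t\}$ or $\{\ep_2 = t\}$ for a torsion section $t$ of order at most $k$.
\end{lemma}

\begin{proof}
Again let $k \ge 2$ and use induction. Identify $(\ep_1, \ep_2) = (s, w - s)$. Then $f_k = \sZ_k$ and $g_k = \sZ_k \circ T$ for the shear $T(s, w) \coloneqq (s + w, w)$. Let $\ell_n \coloneqq s + nw$, so that $\ell_0 = \ep_1$ and $\ell_{-1} = -\ep_2$. Let $\fB$ be the union of the divisors $\{\ell_n = t\}$ with $|n| \le 1$ and $t$ of order at most $k$. For $i < k$, both $f_i$ and $g_i$ are regular outside $\fB$.

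Take the determinant of \eqref{eq:coefficient} with $(\theta_j(x + 2kb))_j$. This expresses $\vartheta(x) \vartheta(k\ell_1) g_k$ in terms of $f_k$ and lower terms. Using $(\theta_j(x - 2ka))_j$ instead expresses $\vartheta(x) \vartheta(k\ell_{-1}) f_k$ in terms of $g_k$ and lower terms. Hence, for an irreducible divisor $\fD \not\subset \fB$,
\begin{equation} \label{eq:shear}
\fD \text{ is polar for } \sZ_k \iff T\fD \text{ is polar for } \sZ_k.
\end{equation}

Let $\fD$ be polar, and suppose first that its $T$-orbit is infinite. All members of the orbit meet a common compact fiber over $\bH$, so only finitely many of them are polar. By \eqref{eq:shear}, the orbit then has a member contained in $\fB$. So it consists of the divisors $\{\ell_n = t\}$ for a fixed $t$ of order at most $k$, and $T$ lowers $n$ by one. Applying \eqref{eq:shear} at the two ends shows that the smallest polar $n$ is at least $-1$ and the largest is at most $0$, as claimed.

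Suppose instead that the orbit is finite. On each curve $\{\tau, w \text{ fixed}\}$, the map $T$ is translation by $w$. For general $w$ this has no finite orbits, so $\fD$ must be a union of such curves. The leading polar coefficient of $(f_k, g_k)$ along $\fD$ solves the homogeneous part of \eqref{eq:recursion}, for an open set of values of $s$. By Lemma~\ref{lem:unique}, this forces $\fD = \{w = t\}$ for a torsion section $t$. By modular invariance we may assume $t \in \bQ$.

Write $\sZ_k = A/B$ with $A \in \Th_k \otimes \cR$ and $B \in \cR$. The order of vanishing of an element of $\cR$ along $\{w = t\}$ is the minimal order of vanishing there of its coefficients in $p$ and $q$. The coefficients of the series $\sZ_k$ are Laurent polynomials in $\kappa^{1/2}$. So $A = B\sZ_k$ vanishes to at least the same order as $B$, and $\fD$ is not polar.
\end{proof}

\subsubsection{} \label{lem:log}

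Write $\log \sum_k \Phi^k \sZ_k = \sum_{k \ge 1} \Phi^k \sW_k$.

\begin{lemma}
Let $t \in \bQ$ have denominator $N$. Along either of the divisors $\{\ep_1 = t\}$ and $\{\ep_2 = t\}$, the function $\sW_k$ has at most a simple pole, and it has no pole unless $N \mid k$. Its residue is invariant under translation of $m$ by $tE_8$.
\end{lemma}

\begin{proof}
We treat $\ep_2$, using the factors $f$ in \eqref{eq:symmetric}, for which $\ep_2 = -2a$. The case of $\ep_1$ is the same using the factors $g$, for which $\ep_1 = 2b$. By Lemma~\ref{lem:poles}, all $g_l$ are regular along $\{2a = -t\}$.

Divide \eqref{eq:symmetric} by $f(\ee(ja)\Phi, m - a\alpha)$. The factors $f$ become the exponentials of
\[ \sum_{i \ge 1} \Phi^i \Big( \ee(\pm 2ira) \, \sW_i(m \mp a\alpha) - \ee(ija) \, \sW_i(m - a\alpha) \Big). \]
Note that $\pm 2r - j$ is even. So by induction on $k$, the residues cancel in every term with $i < k$. The coefficient of $\Phi^k$ then shows that
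\[ \theta_j(x + 2ka) \, \sW_k(m - a\alpha) - \theta_j(x - 2ka) \, \sW_k(m + a\alpha) \]
is regular for $j = 0, 1$. By \eqref{eq:det}, $\vartheta(2ka) \sW_k$ is regular. This is the first claim. If $N \mid k$ then $\theta_j(x + kt) = \theta_j(x - kt)$, so the residue is invariant under translation by $t\alpha$ for every root $\alpha$.
\end{proof}

\subsubsection{}

It follows that $\sZ_k$ has a pole of order at most $\lfloor k/N \rfloor$ along $\{\ep_i = t\}$. By modular invariance, the same bound holds for every torsion section $t$ of order $N$. This bound is exactly the order of vanishing of $\prod_{j \le k} \vartheta(j\ep_i)$. Hence
\[ \phi_k \coloneqq \eta^{12k} \sZ_k \prod_{j=1}^k \vartheta(j\ep_1) \vartheta(j\ep_2) \]
is holomorphic, and it is a Jacobi form of weight $4k$. Its Fourier expansion in $p$ is its expansion in $\Th_k \otimes \bK$, which has no negative powers of $p$ by \ref{sec:general}(ii). So $\phi_k$ is weak.

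\subsection{The normalization} \label{sec:normalization}

\subsubsection{} \label{lem:residue}

It remains to prove that $c = 1$. We do this by comparing the poles of $\sW_k$ with the $k$-fold covers of $\sigma$.

\begin{lemma}
There is a function $C_k(\tau)$ such that
\[ \operatorname*{Res}_{\ep_1 = 1/k} \sW_k = C_k(\tau) \, \frac{\Theta^{(k)}(m)}{\vartheta(k\tau; k\ep_2)}. \]
\end{lemma}

\begin{proof}
For $i < k$, the function $\sZ_i$ is regular along $\{\ep_1 = t_1\}$ whenever $t_1$ has order $k$. So $\sZ_k$ and $\sW_k$ have the same polar part along such a divisor, and the pole is at most simple. By Lemma~\ref{lem:log}, their residue at $\ep_1 = 1/k$ is $\varrho(\tau, \ep_2) \Theta^{(k)}(m)$ for some function $\varrho$. The poles of $\varrho$ lie on torsion sections $\ep_2 = t$.

Fix such a $t$. Apply a modular transformation which takes $(1/k, t)$ to $(t_1, t_2)$ with $t_2 \in \bQ$. Near this point, $(\ep_1 - t_1)(\ep_2 - t_2) \sW_k$ is holomorphic, and its value at $(t_1, t_2)$ is invariant under $t_2 E_8$. Transforming back, we see that $\varrho$ has at most a simple pole at $t$. If it does have a pole, then the zero divisor of $\Theta^{(k)}$ is invariant under translation by $tE_8$.

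This divisor is a principal polarization of $(E_8 \otimes \bC)/(\frac1k E_8 + \tau E_8)$, so no non-trivial translation preserves it. Thus a pole can only occur for $t \in \frac1k \bZ + \tau\bZ$, and $\varrho \cdot \vartheta(k\tau; k\ep_2)$ is holomorphic.

By Proposition~\ref{prop:jacobi} at $\ep_1 = 1/k$, the shifts of $\ep_2$ by $1$ and by $\tau$ multiply $\varrho$ by $(-1)^k$ and by $-\ee(k\tau/2 + k\ep_2)$. These factors are inverse to those of $\vartheta(k\tau; k\ep_2)$. So the product is elliptic in $\ep_2$, and therefore independent of $\ep_2$.
\end{proof}

\subsubsection{}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The coefficient of $\Phi^k$ in the logarithm of the original partition function is $c^k \sW_k$. By \ref{sec:general}(iv), the series $\log \sZ - \log \sZ_\sigma$ contains no class $k\sigma + nF$ with $n < k$. Therefore the term $\lambda = 0$ of $p^{k/2} c^k \sW_k$ is
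\[ \frac{1}{k} \prod_{i=1,2} \frac{1}{\ee(k\ep_i/2) - \ee(-k\ep_i/2)} + O(p^k). \]
Take the residue at $\ep_1 = 1/k$, order by order in $p$, and compare with Lemma~\ref{lem:residue}. The term $\lambda = 0$ of $\Theta^{(k)}$ is $1$, and $\vartheta(k\tau; k\ep_2) = \ee(k\ep_2/2) - \ee(-k\ep_2/2) + O(p^k)$. Hence $c^k \, p^{k/2} C_k(\tau)$ is a non-zero constant modulo $p^k$.

Here $\ep_2$, and with it $\kappa$, is arbitrary. So $c^k$ is independent of $\kappa$ modulo $p^k$. Since $c = 1 + O(p)$, the same is true of $c$. Letting $k \to \infty$, we find that $c$ is independent of $\kappa$.

We can therefore compute $c$ at $\kappa^{1/2} = 1$. There $\sZ$ is the usual stable pair partition function, because the moduli spaces are proper. The equivariant Gromov--Witten/pairs correspondence holds for toric $3$-folds \cite{MOOP, PP}, and hence for $X$ by deformation. It says that, with $q = e^{iu}$, the coefficient of $u^{-2} Q^\beta$ in $\log \sZ$ is the genus-$0$ Gromov--Witten invariant $N_\beta$ of $X$. By section~\ref{sec:degree-one},
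\[ \sum_{n \ge 0} N_{\sigma + nF} \, p^n = c \prod_{n \ge 1} (1 - p^n)^{-12}. \]

For these classes, the space of genus-$0$ stable maps to $S$ has virtual dimension $0$, and its virtual normal bundle in the space of maps to $X$ has rank $0$. So $N_{\sigma + nF}$ is also the genus-$0$ invariant of $S$. Bryan and Leung \cite{BL} proved that the generating series of these invariants is $\prod_{n \ge 1} (1 - p^n)^{-12}$. Hence $c = 1$.
\end{proof}

\end{document}
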